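\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RF}{\mathsf{RF}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\val}{val}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\begin{document}

\title[Random-Facet on Gaussian linear programs]{The Random-Facet simplex
method on Gaussian linear programs: A polynomial average-case bound and
applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical polynomial bounds for the simplex method on random linear
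programs concern parametric pivot rules, whose paths can be read off a
two-dimensional picture. This paper gives a polynomial bound for a rule with no
such description, the Random-Facet rule of Kalai and of Matou\v{s}ek, Sharir and
Welzl. Consider a Gaussian linear program with $N$ inequalities, conditioned to
have a non-empty bounded feasible set of dimension $n$. Started at the optimum
of an independent Gaussian objective, or at the worst vertex, Random-Facet makes
at most
\[
n^3\exp\big(C(\log N)^{9/10}\big)=n^3N^{o(1)}
\]
pivots in expectation, for all $N>n\geq1$. In the worst case the rule is
superpolynomial.

The proof has two main parts. A sign-flipping argument compares the adaptively
chosen subprograms of the recursion with a single Gaussian program. A weighted
first moment estimate shows that one level of recursion reduces the natural size
of a subproblem to its $2/3$-th power, up to logarithmic factors.
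\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results}\label{sec:main}

\subsection{The problem and a motivating question}
Fix integers $1\leq d<N$ and put $n\equiv N-d$. Given $A\in\R^{d\times N}$ with
columns $a_i$, $b\in\R^d$ and $c\in\R^N$, consider the linear program
\begin{equation}\label{eq:LP}
\min\ \ip{c}{x}\quad\text{subject to}\quad
x\in P\equiv\{x\in\R^N_{\geq0}:Ax=b\}.
\end{equation}
Throughout, the entries of $A,b,c$ are i.i.d.\ $\mathcal N(0,1)$. The program is
then almost surely primal and dual non-degenerate, and $P$ is either empty or
$n$-dimensional.

A \emph{basis} is a set $B\subset[N]$ of size $d$. It determines a solution
$x^B$ of $Ax=b$ supported on $B$, whose objective value is the \emph{cost} of
$B$. The basis is \emph{feasible} if $x^B\geq0$. A column $f\notin B$ is
\emph{improving} at $B$ if its reduced cost is negative. A \emph{pivot} brings
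an improving column into a feasible basis, and removes the column selected by
the ratio test. We call $F\subset[N]$ \emph{solvable} if \eqref{eq:LP},
restricted to the columns in $F$, has a finite optimum. In that case $\val(F)$
denotes the optimal value and $\opt(F)$ the unique optimal basis.

Two lines of work on the number of pivots lead to our question.

\subsubsection{Average-case analysis}
Probabilistic analyses of the simplex method go back to Borgwardt \cite{Bor87}
and Smale \cite{Sma83}. In models invariant under sign changes of the
constraints, Haimovich \cite{Hai83} and Adler \cite{Adl83} showed that the
shadow-vertex path between the optima of two objectives has linear expected
length. Quadratic bounds for complete algorithms followed in
\cite{AM85,Tod86,AKS87}. Spielman and Teng \cite{ST04} then obtained polynomial
bounds in the smoothed model; see \cite{BH25} for recent bounds.

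All of these results are about parametric rules, which follow the optimum of a
one-parameter family of programs. Analyzing other pivot rules on random programs
is a long-standing problem; see the survey \cite{Sha87} and the discussion in
\cite{ST04}.

\subsubsection{The Random-Facet rule}
Given a feasible basis $B\subset F$, the procedure $\RF(F,B)$ of Kalai
\cite{Kal92} and of Matou\v{s}ek, Sharir and Welzl \cite{MSW96} computes
$\opt(F)$ as follows.
\begin{enumerate}
\item If $F=B$, return $B$.
\item Draw $f$ uniformly from $F\setminus B$, and compute
$B'\equiv\RF(F\setminus\{f\},B)$.
\item If $f$ is not improving at $B'$, return $B'$. Otherwise pivot $f$ into
$B'$ to get $B''$, and return $\RF(F,B'')$.
\end{enumerate}
Geometrically, the rule optimizes over a random facet through the current
vertex, and only then leaves that facet.

On every program, Random-Facet makes $\exp(O(\sqrt{N\log N}))$ pivots in
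expectation; a refined version appears in \cite{HZ15}. Some programs force
$\exp(\widetilde\Omega(N^{1/3}))$ pivots \cite{FHZ14}. Polynomial bounds are
known on special families of cubes \cite{GHZ98,Gar02}. This leaves the behavior
on a typical program open.

\begin{question}\label{q:main}
Is the expected number of pivots of Random-Facet on a Gaussian linear program
bounded by a polynomial in both dimensions?
\end{question}

\subsection{Some heuristics for the recursion}
The following picture is not used in the proofs, but it explains the exponent
below. Suppose $d\asymp n$, and measure coordinates and reduced costs in units
of their typical spacing. A vertex that differs from the optimum in $k$ columns
has $k$ new coordinates of size about $k$, each with reduced cost about $k$. Its
optimality gap is therefore of order $k^3$. The same exponent was predicted for
near-optimal matchings and tours by Aldous and Percus \cite{AP03}.

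Adding a column with reduced cost $-\varepsilon$ gains about $\varepsilon^2$, so
it should change about $\varepsilon^{2/3}$ columns of the optimal basis. The
resulting call should create about $\varepsilon^{2/3}$ further calls, each with
violation about $\varepsilon^{2/3}$. Starting from $n$ calls with
$\varepsilon\asymp n$, we are led to
\begin{equation}\label{eq:heur}
n\cdot n^{2/3}\cdot n^{4/9}\cdots=n^3
\end{equation}
pivots. The obstacle is that the subprograms are chosen adaptively from
exponentially many, and some of these are nearly degenerate.

\subsection{A polynomial bound: the main theorem}
Let $\mathcal E$ be the event that $P$ is non-empty and bounded. As in
\cite{Hai83,Adl83}, the method starts at the optimum of an auxiliary objective.
Fix $\varrho\in[-1,1]$ and put
$c^0\equiv\varrho c+\sqrt{1-\varrho^2}\,\tilde c$, where
$\tilde c\sim\mathcal N(0,I_N)$ is independent of $(A,b,c)$. On $\mathcal E$,
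let $B_0$ be the optimal basis for $c^0$.

\begin{theorem}\label{thm:main}
Let $T$ be the number of pivots made by $\RF([N],B_0)$. There is a universal
constant $C>0$ such that, for all $1\leq d<N$ and $\varrho\in[-1,1]$,
\[
\E(T\,|\,\mathcal E)\leq n^3\exp\big(C(\log N)^{9/10}\big).
\]
\end{theorem}

This answers Question \ref{q:main} affirmatively, with the exponent suggested by
\eqref{eq:heur}. To our knowledge it is the first bound polynomial in both
dimensions for a classical non-parametric pivot rule on Gaussian programs. Three
comments are in order.
\begin{itemize}
\item For $\varrho=0$ the starting vertex is independent of $c$. For
$\varrho=-1$ it is the vertex with the worst objective value.
\item Conditioning on $\mathcal E$ amounts to choosing a uniformly random
bounded cell in the arrangement of the hyperplanes $\{x_i=0\}$ in $\{Ax=b\}$.
\item The theorem makes no claim about arbitrary starting vertices or the
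smoothed model, and we do not prove a matching lower bound.
\end{itemize}

\subsection{Organization}
Section \ref{sec:app} contains two applications. Section \ref{sec:prelim}
outlines the argument and fixes the tools. Section \ref{sec:level} studies the
vertices created by one new column, and Section \ref{sec:node} studies one
recursive call. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and
the applications in Section \ref{sec:proofapp}.

\subsection{Some further notation}
The letters $C,C_0,C_1,\ldots$ denote positive universal constants; $C$ may
change between occurrences. We write $\|\cdot\|$ for the Euclidean and operator
norms, $\mathsf P_U$ for the orthogonal projection onto $U$, and
$\log_+\equiv0\vee\log$. Subscripts by sets denote restrictions, and $G\cup f$
abbreviates $G\cup\{f\}$. The \emph{rank} of $i\in B$ in $x^B$ is
$|\{i'\in B:x^B_{i'}\leq x^B_i\}|$.

\section{Applications}\label{sec:app}

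\subsection{Application I: Random polytopes in inequality form}
Let $N>n\geq 1$, and consider
\begin{equation}\label{eq:ineq}
\min_{\xi\in\R^n}\ip{\gamma}{\xi}\quad\text{subject to}\quad
\ip{w_i}{\xi}+\beta_i\geq0,\quad i\in[N],
\end{equation}
where all entries of $\gamma,w_i,\beta_i$ are i.i.d.\ $\mathcal N(0,1)$.
Random-Facet is applied to the slack variables.

\begin{corollary}\label{cor:ineq}
Condition on the feasible set of \eqref{eq:ineq} being non-empty and bounded.
Start Random-Facet at the minimizer of an independent standard Gaussian
objective, or at the maximizer of $\ip{\gamma}{\cdot}$. In both cases the
expected number of pivots is at most $n^3\exp(C(\log N)^{9/10})$.
\end{corollary}

\subsection{Application II: Sensitivity of the optimal basis}
The geometric part of the proof also bounds the effect of one new column.

\begin{corollary}\label{cor:warm}
Let $t\geq1\vee\log N$, and condition on $[N-1]$ being solvable. With
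probability at least $1-3e^{-t}$, either $[N]$ is not solvable, or
\[
|\opt([N])\setminus\opt([N-1])|\leq C(n^{2/3}t^{1/3}+t).
\]
\end{corollary}

\section{Overview of the proof and preliminaries}\label{sec:prelim}

\subsection{Brief review of earlier methods}
For a parametric rule, whether a basis lies on the path is an explicit condition
on the data. Its probability can be computed, for instance by flipping signs of
constraints \cite{Hai83,Adl83}, and then summed over bases. For Random-Facet
this condition involves the whole history of the run. The worst-case analysis
\cite{Kal92,MSW96} avoids the history. It counts the columns that can still
leave the basis, and uses no geometry.

\subsection{Our method of proof}
We arrange the pivots in a forest. A node is a pair $(G,f)$: the set $G$ has
just been solved, and $f$ is about to enter. The proof has three ingredients.
\begin{itemize}
\item \emph{Change of measure} (Proposition \ref{prop:transfer}). Exactly one of
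the two signs of a discarded column is non-improving. This cancels the
combinatorial factors created by random sampling. The nodes of depth
$O(\log\log N)$ are therefore dominated by one Gaussian model, at polynomial
cost. The argument combines sign flipping with backwards analysis, in the spirit
of the sampling lemma of \cite{GW01}.
\item \emph{Contraction} (Propositions \ref{prop:level} and \ref{prop:node}). In
that model, except with probability $CN^2e^{-t}$, a node with normalized
violation at most $\kappa^{3/2}$, $\kappa\geq t$, only has children with
normalized violation $O(\kappa\sqrt t)$. After $O(\log\log N)$ levels we reach
$\kappa=O(t)$.
\item \emph{Termination} (Lemma \ref{lem:RF}). At that point few columns can
leave, and few columns with a large reduced cost can be present together. A
two-class version of the worst-case analysis bounds the remaining work by
$e^{o(t)}$.
\end{itemize}

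\subsection{Reduced costs and the planted measure}
Put $p_i\equiv(a_i,c_i)\in\R^{d+1}$. For a basis $B$, let $\nu^B$ be the unit
vector orthogonal to $(p_i)_{i\in B}$ with positive last coordinate, and put
\[
s^B_i\equiv\ip{p_i}{\nu^B}.
\]
These are the reduced costs, up to a common positive factor. Thus, if $Ax=b$,
\begin{equation}\label{eq:gap}
\ip{c}{x}-\ip{c}{x^B}\quad\text{has the sign of}\quad\sum_{i\notin B}s_i^Bx_i .
\end{equation}
Let $\mathcal F_S\equiv\sigma(b,(p_i)_{i\in S})$. Given $\mathcal F_B$, the
variables $s_i^B$, $i\notin B$, are i.i.d.\ $\mathcal N(0,1)$.

Fix disjoint sets $B,J$ with $|B|=d$ and $|J|=j$. Put $G\equiv B\cup J$ and
$h\equiv j+1$, and fix $f\notin G$. The event
\[
\mathcal O\equiv\{\opt(G)=B\}=\{x^B_B>0,\ s^B_J>0\}
\]
has probability $2^{-d-j}$. We write
$\Prob_\ast\equiv\Prob(\cdot\,|\,\mathcal O)$, and abbreviate $\nu\equiv\nu^B$
and $s\equiv s^B$. Under $\Prob_\ast$ and given $\mathcal F_{B\cup f}$, the
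vectors $p_i$, $i\in J$, are independent standard Gaussians conditioned on
$\ip{p_i}{\nu}>0$.

An arrangement of $N$ hyperplanes in general position in $\R^n$ has
$\binom{N-1}{n}$ bounded cells \cite{Buc43}. Flipping signs of columns therefore
gives
\begin{equation}\label{eq:PE}
\Prob(\mathcal E)=\binom{N-1}{n}2^{-N}=\frac dN\binom Nd2^{-N}.
\end{equation}

\subsection{The pivot forest}
Unrolling its first recursive call shows that $\RF(F,B)$ works as follows. It
draws a uniform order $\pi_1,\pi_2,\ldots$ of $F\setminus B$, and solves the
sets $G_i\equiv B\cup\{\pi_1,\ldots,\pi_i\}$ in turn. If $\pi_{i+1}$ is
improving at $\opt(G_i)$, it pivots and calls $\RF$ on $G_{i+1}$ with a fresh
order.

Call a pair $(G,f)$ \emph{admissible} if $G$ and $G\cup f$ are solvable and $f$
is improving at $B\equiv\opt(G)$. Let $\ell$ be the column that leaves when $f$
enters, and put $\widetilde B\equiv(B\setminus \ell)\cup f$. Draw a fresh
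uniform order $\pi$ of $(G\setminus B)\cup\ell$. The \emph{children} of $(G,f)$
are the admissible pairs among
\[
(G_i,\pi_{i+1}),\qquad G_i\equiv\widetilde B\cup\{\pi_1,\ldots,\pi_i\},\quad
0\leq i\leq j .
\]
Every such $G_i$ is solvable and contains $f$ in its optimal basis, because
$\widetilde B$ has cost below $\val(G)$.

Whenever the full program has an optimal basis $B_0$ for $c^0$, the \emph{roots}
are the admissible pairs obtained in the same way from $B_0$ and a uniform order
of $[N]\setminus B_0$. Otherwise there are no roots. Roots have depth $0$. On
$\mathcal E$, the nodes of this forest correspond bijectively to the pivots, so
$T$ is the number of nodes.

\subsection{Some standard probabilistic tools}
We use three facts.
\begin{enumerate}
\item[(F1)] If $M$ is a standard Gaussian matrix with at most $k+1$ rows and
columns, $k\geq 1$, then $\E e^{\|M\|^2/4}\leq C^k$. This follows from
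$\Prob(\|M\|>2\sqrt{k+1}+y)\leq e^{-y^2/2}$ \cite[Theorem II.13]{DS01}.
\item[(F2)] Let $M$ be a standard Gaussian $(k-1)\times k$ matrix, and let $u$
be a unit vector in its kernel, with a random sign. Then $u$ is uniform on the
sphere. Given $u$, the restriction $M|_{u^\perp}$ has density proportional to
$|\det|$ with respect to the standard Gaussian law. This is the linear
Blaschke--Petkantschin formula \cite[Theorem 7.2.1]{SW08}.
\item[(F3)] A sum of independent indicators with mean at most $\mu$ exceeds
$e^2\mu$ with probability at most $e^{-\mu}$.
\end{enumerate}

\section{The vertices created by one column}\label{sec:level}

Fix $B,J,f$ as above and work under $\Prob_\ast$. Let $\mathcal L$ be the set of
feasible bases $B'\subset G\cup f$ of smaller cost than $B$. Each of them
contains $f$. Let $\varphi(B')\in(0,\pi)$ be the angle between $\nu$ and
$\nu^{B'}$.

\begin{proposition}\label{prop:level}
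Let $\kappa\geq1\vee\log N$ and $\tau_m\equiv e^m\kappa/h$. Let $\mathcal J$ be
a fixed family of at most $N$ subsets of $J$. The following holds with
$\Prob_\ast$-probability at least $1-e^{-\kappa}$. If $(G,f)$ is admissible and
$h|s_f|\leq\kappa^{3/2}$, then for every $B'\in\mathcal L$:
\begin{enumerate}
\item $|B'\setminus B|\leq C\kappa$. The rank of $f$ in $x^{B'}$, and the rank
of each element of $B\setminus B'$ in $x^B$, are at most $C\kappa^{3/2}$.
\item For every integer $m\geq C$ with $\tau_m\leq1$, at most $C\kappa/m$
columns $i\in B'\cap J$ have $s_i\geq\tau_m$.
\item If $J'\in\mathcal J$ and $s_i^{B'}\geq0$ for all $i\in J'$, then
$(|J'|+2)\varphi(B')\leq C\kappa$.
\end{enumerate}
\end{proposition}

A plain first moment of $|\mathcal L|$ loses a logarithmic factor, caused by
columns that have a large reduced cost and enter at a tiny value. We discount
these columns in the first moment, and show afterwards that the discount is
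small.

\subsection{A weighted first moment}
For a basis $B'\subset G\cup f$ containing $f$, put
\[
E\equiv B'\setminus B,\quad L\equiv B\setminus B',\quad I\equiv B\cap B',\quad
k\equiv|E|,\quad x\equiv x^B,\quad x'\equiv x^{B'} .
\]
Let $u\equiv x'_E/\|x'_E\|$, and let $p_E$ be the $(d+1)\times k$ matrix with
columns $p_i$, $i\in E$. Put $Y\equiv p_E(\mathrm{id}-uu^\top)$. Let
$V\subset\R^{d+1}$ be the orthogonal complement of $(p_i)_{i\in I}$, which has
dimension $k+1$. Define
\begin{align*}
\chi&\equiv\|\mathsf P_VY\|,\qquad
Q\equiv\sum_{i\in E\setminus f}\sqrt{\log_+(h|s_i|/\kappa)},\\
\Xi&\equiv\big|\{i\in I:\ x_i\leq\|x_L\|\text{ or }x'_i\leq\|x'_E\|\}\big| .
\end{align*}
These quantities are $\mathcal F_{B\cup E}$-measurable.

The first lemma accounts for primal feasibility. It uses the Gale transform of a
Gaussian matrix, as in \cite{BV94}.

\begin{lemma}\label{lem:primal}
Under the unconditioned measure,
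\[
\binom dk\,\E\Big[\one\{x_B>0,\ x'_I>0\}\,e^{\Xi^{2/3}/8}\Big]\leq2^{-d}C^k .
\]
\end{lemma}

\begin{proof}
The kernel of $[-b,A_{B\cup E}]$ is a uniformly distributed subspace of
dimension $k+1$. We may realize it as the column space of a matrix with i.i.d.\
rows $w_0$ and $w_i$, $i\in B\cup E$, distributed as $\mathcal N(0,I_{k+1})$.
Let $\xi,\xi'$ be the unit vectors with $w_E\xi=0$, $w_L\xi'=0$ and
$\ip{w_0}{\xi},\ip{w_0}{\xi'}>0$. Then $x_i$ is a positive multiple of
$X_i\equiv\ip{w_i}{\xi}$, with a factor independent of $i$. The same holds for
$x_i'$ and $X_i'\equiv\ip{w_i}{\xi'}$.

Let $\theta$ be the angle between $\xi$ and $\xi'$, and put
$\omega\equiv1\vee\|w_E\|\vee\|w_L\|$. We have
$\|X_L\|=\|w_L(\xi-\xi')\|\leq\theta\omega$, and likewise
$\|X'_E\|\leq\theta\omega$. Given $w_0,w_E,w_L$, the pairs $(X_i,X_i')$,
$i\in I$, are independent, and each satisfies
\begin{align*}
\E\Big[\one\{X_i,X_i'>0\}\Big(1+\frac{\one\{X_i\wedge X_i'\leq\theta\omega\}}
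{12\omega}\Big)\Big]
\leq\frac{\pi-\theta}{2\pi}+\frac{\theta}{6\sqrt{2\pi}}
\leq\frac12e^{-\theta/(2\pi)} .
\end{align*}
Next, $1+1/(12\omega)\geq e^{1/(24\omega)}$, and the AM--GM inequality gives
$\Xi^{2/3}/8\leq\Xi/(24\omega)+\omega^2/4$. Hence the expectation in the lemma
is at most
\[
2^{k-d}\,\E\exp\big(\omega^2/4-(d-k)\theta/(2\pi)\big).
\]

The angle $\theta$ is at least the acute angle $\theta_0$ between the lines
$\R\xi$ and $\R\xi'$. By rotation invariance, $\theta_0$ is independent of
$\omega$, and $\sin^2\theta_0\sim\mathrm{Beta}(k/2,1/2)$. So
$\Prob(\theta_0\leq y)\leq y^k$, and $\E e^{-\lambda\theta_0}\leq k!\lambda^{-k}$
for $\lambda>0$. If $k\leq d/2$, this gives
$\binom dk\E e^{-(d-k)\theta_0/(2\pi)}\leq(4\pi)^k$. If $k>d/2$, then
$\binom dk\leq4^k$. Now apply (F1).
\end{proof}

The second lemma adds the cost constraint. Put
\[
W(B')\equiv(1+k/\kappa)^{k/2}\exp\big(\chi^2/8+\Xi^{2/3}/8-Q\big).
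\]

\begin{lemma}\label{lem:moment}
For $\kappa\geq1\vee\log N$,
\[
\E_\ast\Big[\one\{h|s_f|\leq\kappa^{3/2}\}\sum_{B'\in\mathcal L}W(B')\Big]
\leq e^{C\kappa}.
\]
\end{lemma}

\begin{proof}
Put $\eta\equiv\kappa^{3/2}/h$ and fix $B'$. If $\mathcal O$ holds,
$B'\in\mathcal L$ and $|s_f|\leq\eta$, then \eqref{eq:gap} shows that
\[
\mathcal D\equiv\Big\{u>0,\quad s_{E\setminus f}>0,\quad
\sum_{i\in E\setminus f}s_iu_i\leq\eta\Big\}
\]
occurs. Steps 1 and 2 take place under the unconditioned measure.

\smallskip\noindent(\textbf{Step 1}). We first separate $u$ and $Y$ from the
quantities in Lemma \ref{lem:primal}. Condition on $\mathcal F_B$. Let
$U\subset\R^d\times\{0\}$ be the orthogonal complement in $\R^d$ of $b$ and
$(a_i)_{i\in I}$. Then $\dim U=k-1$, $U\subset V$, and $u$ spans the kernel of
the standard Gaussian matrix $\mathsf P_Up_E$.

Give $u$ a random sign for the moment, and put $v\equiv p_Eu$. By (F2), and
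because $\mathsf P_{U^\perp}p_E$ is independent of $\mathsf P_Up_E$, the
following hold. The vector $u$ is uniform and independent of $v$. Given $(u,v)$,
the map $Y|_{u^\perp}$ has density proportional to
$|\det\mathsf P_UY|_{u^\perp}|$ with respect to the standard Gaussian law.

Write $x_E'=\zeta u$. The equation $A_Ix_I'+\zeta v_{[d]}=b$ determines
$(x'_I,\zeta)$ from $\mathcal F_B$ and $v$. Restoring the original sign of $u$
means conditioning on $\zeta>0$, which changes only the law of $v$. Then $x$,
$x'_I$ and $\Xi$ are measurable with respect to $(\mathcal F_B,v)$, and the
conditional law of $(u,Y)$ is as just described.

\smallskip\noindent(\textbf{Step 2}). We claim that
\begin{equation}\label{eq:dual}
\E\big[\one_{\mathcal D}\,e^{\chi^2/8-Q}\,\big|\,\mathcal F_B,v\big]\leq
C^k\Big[\frac{\kappa}{h}\big(1+2\sqrt{\kappa/k}\big)\Big]^{(k-2)_+}.
\end{equation}
Put $z\equiv Y^\top\nu$, so that $s_E=z+\ip{v}{\nu}u$. A standard Gaussian
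determinant of order $k-1$ has mean absolute value at least
$(\sqrt k/C)^{k-1}$. The density in Step 1 is therefore at most
$(C\chi/\sqrt k)^{k-1}\leq C^ke^{\chi^2/8}$.

Since $\nu\in V$, we have $\chi^2\leq\|z\|^2+\|Y'\|^2$, where $Y'$ consists of
the other $k$ rows of $\mathsf P_VY$ in an orthonormal basis containing $\nu$.
Under the standard Gaussian law, $Y'$ is independent of $z$. So (F1) gives, for
every measurable $\psi\geq0$,
\begin{equation}\label{eq:tilt}
\E\big[e^{\chi^2/8}\psi(z)\,\big|\,\mathcal F_B,v,u\big]
\leq C^k\,\E\big[e^{\|g\|^2/4}\psi(g)\big]\leq C^k\,\E\psi(\sqrt2g),
\end{equation}
where $g\sim\mathcal N(0,\mathrm{id}-uu^\top)$. Taking $\psi=1$ proves
\eqref{eq:dual} for $k\leq2$.

Let $k\geq3$. Obtain $S$ from $E\setminus f$ by deleting an index that maximizes
$|u_i|$. Then $|S|=k-2$ and $\|u_S\|^2\leq1-1/k$, so the density of
$\sqrt2g_S$ is at most $\sqrt k$. There are $k-1$ possible sets $S$. For each
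fixed one, $u_S$ is uniform on the unit ball of $\R^{k-2}$, with density at most
$(C\sqrt k)^{k-2}$. On $\mathcal D$ we have
\[
1\leq e^{2k}\prod_{i\in S}\exp(-ks_iu_i/\eta-ku_i^2),\qquad
e^{-Q}\leq\prod_{i\in S}\phi(s_i),
\]
where $\phi(y)\equiv\exp(-\sqrt{\log_+(hy/\kappa)})$. By \eqref{eq:tilt}, the
left side of \eqref{eq:dual} is thus at most $C^k\Upsilon^{k-2}$, with
\begin{align*}
\Upsilon&\equiv\sqrt k\int_0^\infty\!\!\int_0^\infty
\phi(y)e^{-kyr/\eta-kr^2}\,\mathrm dr\,\mathrm dy
\leq\int_0^\infty\phi(y)\Big(1\wedge\frac{\eta}{\sqrt k\,y}\Big)\mathrm dy\\
&\leq\frac\kappa h+\frac\eta{\sqrt k}\int_0^\infty e^{-\sqrt r}\,\mathrm dr
=\frac\kappa h\big(1+2\sqrt{\kappa/k}\big).
\end{align*}
This proves \eqref{eq:dual}.

\smallskip\noindent(\textbf{Step 3}). We now sum over $B'$. The conditions
$s_i>0$ for $i\in J\setminus E$ contribute the factor $2^{-(j-k+1)}$, and
$\Prob(\mathcal O)=2^{-d-j}$. There are $\binom dk$ choices of $L$, and
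$\binom j{k-1}\leq NC^k(h/k)^{(k-2)_+}$ choices of $E$. By Lemma
\ref{lem:primal} and \eqref{eq:dual}, the bases with a given $k$ contribute at
most
\[
NC^k(1+k/\kappa)^{k/2}\Big[\frac\kappa k\big(1+2\sqrt{\kappa/k}\big)
\Big]^{(k-2)_+}.
\]
This is at most $N(C\kappa/k)^{3k/2}$ for $k\leq\kappa$, and at most
$Nk^2(C\kappa/k)^{k/2}$ for $k>\kappa$. Both are bounded by $N^3e^{C\kappa}$.
Sum over $k\leq N$ and use $\log N\leq\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:level}}
\noindent(\textbf{Step 1}). We attach two kinds of tests to each $B'$. Under
$\Prob_\ast$ and given $\mathcal F_{B\cup E}$, the $h-k$ pairs
$(s_i,s_i^{B'})$, $i\in J\setminus E$, are independent copies of
$(|g|,|g|\cos\varphi+g'\sin\varphi)$. Here $\varphi=\varphi(B')$, and $g,g'$ are
independent $\mathcal N(0,1)$ variables.

For $J'\in\mathcal J$, say that $B'$ passes the test $J'$ if $s_i^{B'}\geq0$ for
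all $i\in J'$. Each column of $J'\setminus E$ complies with probability
$1-\varphi/\pi$. So the test is passed with conditional probability at most
$e^{-X}$, where
\[
X=X_{J'}\equiv\varphi\,(|J'|-k)_+/\pi .
\]

For an integer $m\geq1$ with $\tau_m\leq1$, say that $B'$ passes the test $m$ if
$s_i^{B'}\geq0$ for all $i\in J$ with $s_i\geq\tau_m$. A column violates this if
$\tau_m\leq|g|\leq2\tau_m$ and $g'<-2\tau_m/\sin\varphi$. So the test is passed
with conditional probability at most $e^{-X}$, where
\[
X=X_m\equiv C^{-1}(h-k)\,\tau_m\exp(-4\tau_m^2/\sin^2\varphi).
\]

There are at most $2N$ tests. Multiplying $W(B')$ by
$1+\sum_{\text{passed tests}}e^X$ therefore increases the expectation in Lemma
\ref{lem:moment} by a factor of at most $3N$. By Markov's inequality, with
probability at least $1-e^{-\kappa}$, the bound $h|s_f|\leq\kappa^{3/2}$ implies
\begin{equation}\label{eq:master}
\frac k2\log\Big(1+\frac k\kappa\Big)+\frac{\chi^2}8+\frac{\Xi^{2/3}}8+X
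\leq Q+C\kappa\qquad\text{for all }B'\in\mathcal L .
\end{equation}
Here $X$ may be $0$ or the exponent of any test passed by $B'$. The rest of the
proof is deterministic. We assume \eqref{eq:master} and that $(G,f)$ is
admissible.

\smallskip\noindent(\textbf{Step 2}). Put
$\Theta\equiv\kappa\vee\max_{B'\in\mathcal L}Q(B')$ and
$\lambda\equiv\log(e\Theta/\kappa)\geq1$. By \eqref{eq:master}, every
$B'\in\mathcal L$ satisfies
\begin{equation}\label{eq:crude}
k\leq C\Theta/\lambda,\qquad\chi^2+\Xi^{2/3}+X\leq C\Theta .
\end{equation}
Recall that $z=Y^\top\nu=s_E-\ip{s_E}{u}u$. For $B'\in\mathcal L$ we have $u>0$
and $\ip{s_E}{u}<0$, so $z_i\geq s_i>0$ for $i\in E\setminus f$. Also
$Y^\top\nu^{B'}=0$, and $\nu-(\cos\varphi)\nu^{B'}$ is a vector of length
$\sin\varphi$ in $V$. Consequently
\begin{equation}\label{eq:flat}
\|s_{E\setminus f}\|\leq\|z\|\leq\chi\sin\varphi .
\end{equation}

Let $m_0\equiv\lceil C_1\lambda\rceil$ with $C_1$ large, and put
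$H_m\equiv\{i\in J:s_i\geq\tau_m\}$. We claim that
\begin{equation}\label{eq:expensive}
|B'\cap H_m|\leq C\Theta/m\qquad
\text{for }B'\in\mathcal L,\ m\geq m_0,\ \tau_m\leq1 .
\end{equation}
Suppose $q\equiv|B'\cap H_m|\geq1$. The set $B'\cup H_m$ is feasible and
contained in the solvable set $G\cup f$, so $B''\equiv\opt(B'\cup H_m)$ exists.
This basis belongs to $\mathcal L$ and passes the test $m$. Since
$B''\setminus H_m\subset B'\setminus H_m$, it contains at least $q$ columns of
$H_m$.

Apply \eqref{eq:crude} and \eqref{eq:flat} to $B''$. They give
$\tau_m^2/\sin^2\varphi\leq\chi^2/q\leq C\Theta/q$. Moreover
$h\geq e^{m_0}\kappa\geq2k$ if $C_1$ is large. Hence
\[
C\Theta\geq X_m\geq C^{-1}\kappa\exp(m-C\Theta/q).
\]
Thus $m\leq C\lambda+C\Theta/q$, with $C$ independent of $C_1$. For large $C_1$
this proves \eqref{eq:expensive}.

\smallskip\noindent(\textbf{Step 3}). Finally we bound $\Theta$. For
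$i\in E\setminus f$, splitting $s_i$ at the value $1$ gives
\[
\sqrt{\log_+(hs_i/\kappa)}\leq\sqrt{m_0}
+\sum_{m\geq m_0:\ \tau_m\leq1}\frac{\one\{i\in H_m\}}{\sqrt m}+s_i .
\]
Sum over $i$ and use \eqref{eq:crude}--\eqref{eq:expensive}. For every
$B'\in\mathcal L$,
\[
Q\leq k\sqrt{m_0}+C\Theta\sum_{m\geq m_0}m^{-3/2}+\sqrt k\,\chi
\leq C\Theta/\sqrt\lambda .
\]
So either $\Theta=\kappa$, or $\Theta\leq C\Theta/\sqrt\lambda$. In both cases
$\lambda\leq C$, and hence $\Theta\leq C\kappa$.

The ranks in claim (1) are at most $\Xi+k$, so (1) follows from
\eqref{eq:crude}. Claim (2) is \eqref{eq:expensive}. Claim (3) follows from
$X_{J'}\leq C\kappa$, $k\leq C\kappa$ and $\varphi\leq\pi$. \qed

\section{One recursive call}\label{sec:node}

\subsection{A worst-case bound with two classes of columns}
Let $\mathsf V(F,B)$ be one plus the expected number of pivots of $\RF(F,B)$,
for fixed data. The next lemma adapts the counting of frozen columns from
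\cite{Kal92,MSW96}.

\begin{lemma}\label{lem:RF}
Let $F_1=\mathcal Z\sqcup\mathcal C\sqcup\mathcal X$ be solvable, and let
$B_1\subset F_1$ be a feasible basis. Suppose that every feasible basis in $F_1$
of cost at most that of $B_1$ contains $\mathcal Z$, and contains at most $K_1$
elements of $\mathcal X$, where $K_1$ is an integer. Put
$K_0\equiv d-|\mathcal Z|$. Then for $\delta\in(0,1]$,
\[
\mathsf V(F_1,B_1)\leq(1+\delta)^{K_0}\Big(\frac{2K_1+1}\delta\Big)^{K_1}
\Big(\frac2\delta\Big)^{K_1+2/\delta}(1+|\mathcal C|)^{2/\delta}
(1+|\mathcal X|)^\delta .
\]
\end{lemma}

\begin{proof}
Consider states $(F,B)$ with $B\subset F\subset F_1$, where $B$ is feasible and
costs at most as much as $B_1$. We have $\mathsf V(B,B)=1$, and otherwise
\begin{equation}\label{eq:rec}
\mathsf V(F,B)=\frac1{|F\setminus B|}\sum_{f\in F\setminus B}
\Big[\mathsf V(F\setminus f,B)+\one\{f\in\opt(F)\}\,\mathsf V(F,B_f)\Big],
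\end{equation}
where $B_f$ results from pivoting $f$ into $\opt(F\setminus f)$.

Call a column \emph{frozen} at $(F,B)$ if it lies in every feasible basis in $F$
that costs at most as much as $B$. Frozen columns stay frozen in all states on
the right of \eqref{eq:rec}. Let $\alpha$ be $K_0$ minus the number of frozen
columns in $\mathcal C$. Let $\beta$ be $K_1$ minus the number of frozen columns
in $\mathcal X$. Put $\gamma\equiv|F\cap\mathcal C|-K_0+K_1$ and
$\gamma'\equiv|F\cap\mathcal X|$. Then $\alpha,\beta\geq0$, and
\[
\mu\equiv|(F\setminus B)\cap\mathcal C|\in[\gamma-K_1,\gamma],\qquad
\mu'\equiv|(F\setminus B)\cap\mathcal X|\in[\gamma'-K_1,\gamma'].
\]
Let $\psi_i\equiv\delta/2$ for $i\leq K_1+2/\delta$, and
$\psi_i\equiv1-1/(\delta(i-K_1))$ otherwise. With $D\equiv(2K_1+1)/\delta$,
define
\[
\Phi(F,B)\equiv(1+\delta)^\alpha D^\beta(1+\gamma')^\delta
\prod_{i=1}^\gamma\psi_i^{-1}\geq1 .
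\]
We prove $\mathsf V\leq\Phi$ by induction on $|F|$ and on the cost of $B$. It
suffices to show that, with $\Phi$ in place of $\mathsf V$, the sum in
\eqref{eq:rec} is at most $(\mu+\mu')\Phi(F,B)$.

List the elements $f_1,f_2,\ldots$ of $(\opt(F)\setminus B)\cap\mathcal C$ in
non-increasing order of $\val(F\setminus f_i)$. None is frozen at $(F,B)$. The
cost of $B_{f_i}$ is below $\val(F\setminus f_{i'})$ for all $i'\leq i$, so
$f_1,\ldots,f_i$ are frozen at $(F,B_{f_i})$. Divided by $\Phi(F,B)$, the terms
with $f\in\mathcal C$ therefore add up to at most
\[
\mu\psi_\gamma+\sum_{i=1}^\mu(1+\delta)^{-i}\leq\mu .
\]
Indeed, for $\gamma\leq K_1+2/\delta$ we use $\delta/2+1/(1+\delta)\leq1$. For
larger $\gamma$ we have $\mu\psi_\gamma\leq\mu-1/\delta$, while the sum is at
most $1/\delta$.

Similarly, each $f\in(\opt(F)\setminus B)\cap\mathcal X$ is newly frozen at
$(F,B_f)$, and there are at most $K_1\wedge\mu'$ such columns. So the terms with
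$f\in\mathcal X$ add up to at most
\[
\mu'\Big(1-\frac\delta{1+\gamma'}\Big)+\frac{K_1\wedge\mu'}D\leq\mu',
\]
because
$(K_1\wedge\mu')(1+\gamma')\leq(K_1\wedge\mu')(1+\mu'+K_1)\leq\mu'(2K_1+1)$.

This completes the induction. The stated bound follows from
$\gamma-K_1\leq|\mathcal C|$ and from $(1-y)^{-1}\leq e^{2y}$ for
$0\leq y\leq1/2$.
\end{proof}

\subsection{The children of a Gaussian node}
We return to $\Prob_\ast$, now including the random order at the node $(G,f)$.

\begin{proposition}\label{prop:node}
There is a constant $C_0\geq2$ such that, for $\kappa\geq t\geq C\log N$, the
following holds with $\Prob_\ast$-probability at least $1-CN^2e^{-t}$. If
$(G,f)$ is admissible and $h|s_f|\leq\kappa^{3/2}$, then:
\begin{enumerate}
\item $\mathsf V(G\cup f,\widetilde B)\leq\exp(C\kappa^{9/10})$.
\item The node $(G,f)$ has at most $C_0\kappa t^{3/2}$ children.
\item For each child $(G_i,f')$, with $B'\equiv\opt(G_i)$, the rank of $f$ in
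$x^{B'}$ is at most $C_0\kappa^{3/2}$, and
\[
(i+1)|s^{B'}_{f'}|\leq C_0\kappa\sqrt t .
\]
If $\ell\notin G_i$, then also $(i+1)|s^{B'}_\ell|\leq C_0\kappa\sqrt t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Generate $\pi$ as an order of $J\cup\{\ast\}$, where the symbol $\ast$ stands
for $\ell$. This order is independent of the data, and we condition on it. The
sets $J_i\equiv J\cap\{\pi_1,\ldots,\pi_i\}$ are then fixed, and
$|J_i|\geq i-1$. We work on the event of Proposition \ref{prop:level} with
$\mathcal J=\{J_0,\ldots,J_j\}$.

Write $\nu_i\equiv\nu^{\opt(G_i)}$ whenever $G_i$ is defined and solvable. Since
$\opt(G_i)\in\mathcal L$, Proposition \ref{prop:level} gives the rank bound in
(3), as well as
\begin{equation}\label{eq:angle}
\|\nu-\nu_i\|\leq C\kappa/(i+1).
\end{equation}

\smallskip\noindent(\textbf{Step 1}). We first treat the columns in $J$. Let
$f'=\pi_{i+1}\in J$. The vector $\nu_i$ is
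$\mathcal F_{B\cup f\cup J_i}$-measurable. Given this $\sigma$-field, $p_{f'}$
is a standard Gaussian vector conditioned on an event of probability $1/2$. So,
except with probability $4e^{-t}$,
\[
|\ip{p_{f'}}{\nu-\nu_i}|\leq\sqrt{2t}\,\|\nu-\nu_i\| .
\]
If $f'$ is improving at $B'=\opt(G_i)$, then
$\ip{p_{f'}}{\nu_i}<0<\ip{p_{f'}}{\nu}$. With \eqref{eq:angle} this gives
\begin{equation}\label{eq:both}
s_{f'}+|s_{f'}^{B'}|\leq C\kappa\sqrt t/(i+1).
\end{equation}
A union bound over $i$ proves (3) for $f'\in J$.

The events $\{s_{\pi_{i+1}}\leq C\kappa\sqrt t/(i+1)\}$, for $\pi_{i+1}\in J$,
are independent. Their probabilities sum to at most
$C\kappa\sqrt t(1+\log N)\leq C\kappa t^{3/2}$. At most one child has $f'=\ell$.
So (2) follows from \eqref{eq:both} and (F3).

\smallskip\noindent(\textbf{Step 2}). Next we treat the leaving column. Fix
$\ell_0\in B$, and an index $i$ with $\ast\notin\{\pi_1,\ldots,\pi_i\}$. Put
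$B^\circ\equiv(B\setminus\ell_0)\cup f$ and
$\nu'\equiv\nu^{\opt(B^\circ\cup J_i)}$, when the latter exists. On
$\{\ell=\ell_0\}$ we have $\nu_i=\nu'$, and $\nu'$ does not depend on
$p_{\ell_0}$. Moreover,
\[
\mathcal O\cap\{\ell=\ell_0\}\subset
\mathcal O'\equiv\{B^\circ\text{ is feasible},\ s_J>0\},\qquad
\Prob(\mathcal O')=2^{-d-j}=\Prob(\mathcal O).
\]

Under the unconditioned measure, write $p_{\ell_0}=p^\parallel+p^\perp$. Here
$p^\parallel$ lies in the span of $(p_{i'})_{i'\in B\setminus\ell_0}$, and
$p^\perp$ lies in its two-dimensional orthogonal complement. Condition on all
other data and on the direction of $p^\perp$. This determines $\nu$, $\nu'$ and
$\mathcal O'$. It leaves $p^\parallel$ standard Gaussian, and
$\|p^\perp\|^2$ chi-squared with two degrees of freedom. Since
$\ip{p_{\ell_0}}{\nu}=0$, we get
\[
|\ip{p_{\ell_0}}{\nu'}|=|\ip{p_{\ell_0}}{\nu'-\nu}|
\leq2\sqrt{2t}\,\|\nu'-\nu\|,
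\]
except with conditional probability $3e^{-t}$. Hence the
$\Prob_\ast$-probability that $\ell=\ell_0$ and this bound fails is at most
$3e^{-t}$. A union bound over $(\ell_0,i)$ and \eqref{eq:angle} prove the
assertion about $\ell$ in (3). This also covers the case $f'=\ell$.

\smallskip\noindent(\textbf{Step 3}). It remains to prove (1). Let
$m\equiv\lceil\kappa^{1/8}\rceil$, which exceeds the constant in Proposition
\ref{prop:level}-(2) because $\kappa\geq C\log N$. Let $\mathcal Z$ consist of
the elements of $B$ whose rank in $x^B$ exceeds the bound in Proposition
\ref{prop:level}-(1). Let $\mathcal X\equiv\{i\in J:s_i\geq\tau_m\}$ if
$\tau_m\leq1$, and $\mathcal X\equiv\emptyset$ otherwise. Let $\mathcal C$ be
the rest of $G\cup f$.

By Proposition \ref{prop:level}, Lemma \ref{lem:RF} applies to
$(G\cup f,\widetilde B)$ with $K_0\leq C\kappa^{3/2}$ and
$K_1\leq C\kappa^{7/8}$. We also have $|J\setminus\mathcal X|\leq e^{m+2}\kappa$,
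except with probability $e^{-t}$. This is (F3) if $\tau_m\leq1$, and it is
immediate otherwise. Thus $\log(1+|\mathcal C|)\leq C\kappa^{1/8}$, while
$\log(1+|\mathcal X|)\leq\log N\leq\kappa$. The choice $\delta=\kappa^{-3/4}$
yields
\[
\log\mathsf V(G\cup f,\widetilde B)\leq C\kappa^{7/8}\log\kappa
\leq C\kappa^{9/10}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $t\geq t_0\equiv C_2\log N$, with $C_2$ large. For $r\geq0$ put
\[
\kappa_r\equiv C_0^2\,t\,n^{(2/3)^{r+1}},\qquad R_r\equiv C_0\kappa_r^{3/2}.
\]
These parameters satisfy
\begin{equation}\label{eq:kappa}
\kappa_0^{3/2}\geq n\sqrt{2t},\qquad
\kappa_{r+1}^{3/2}=C_0\kappa_r\sqrt t\leq R_r,\qquad
\prod_{r'<r}\kappa_{r'}\leq n^2(C_0^2t)^r .
\end{equation}

\subsection{A change of measure for regular nodes}
Every root is called \emph{regular}. Let $(G,f)$ be a regular node of depth $r$
with leaving column $\ell$. Let $(G',f')$ be a child of it, with $|G'|=d+i$ and
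$B'\equiv\opt(G')$. The child is \emph{regular} if:
\begin{enumerate}
\item[(R1)] $(i+1)|s^{B'}_{f'}|\leq\kappa_{r+1}^{3/2}$;
\item[(R2)] the rank of $f$ in $x^{B'}$ is at most $R_r$;
\item[(R3)] either $\ell\in G'$, or $(i+1)|s_\ell^{B'}|\leq R_r$.
\end{enumerate}
Conditions (R2) and (R3) limit the ways in which a parent can be reconstructed
from its child. Let $\mathsf N_r(G,f)$ be the number of regular nodes of depth
$r$ that are equal to $(G,f)$. We do not condition on $\mathcal E$ here.

\begin{proposition}\label{prop:transfer}
Put $M_0\equiv2$ and $M_{r+1}\equiv3R_r^2(1+\log N)M_r$. For every $G$ with
$|G|=d+j$ and every $f\notin G$,
\[
\E\big[\mathsf N_r(G,f)\,\big|\,\mathcal F_{G\cup f}\big]\leq
\frac{M_r\,2^{j-n}}{(j+1)\binom{n-1}j}.
\]
\end{proposition}

\begin{proof}
We use induction on $r$. For $(G,f)$ to be a root we need $B_0\subset G$. Then
$B_0$ is the $c^0$-optimal basis of $G$, and the $n-j-1$ columns outside
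$G\cup f$ are non-improving for $c^0$ at that basis. Given
$\mathcal F_{G\cup f}$ and $c^0_G$, this has probability at most $2^{j+1-n}$,
because the vectors $(a_i,c^0_i)$ are independent and symmetric. In addition,
the initial order must begin with the set $G\setminus B_0$, followed by $f$.
This has probability $1/(n\binom{n-1}j)$. Since $j+1\leq n$, the case $r=0$
follows.

Now fix $(G',f')$ with $|G'|=d+i$, and put
$\mathcal F'\equiv\mathcal F_{G'\cup f'}$. Call $(G,f)$ a \emph{candidate} if it
is admissible, $\widetilde B\subset G'$, $G'\cup f'\subset G\cup f$, and (R2)
and (R3) hold. Being a candidate is an $\mathcal F_{G\cup f}$-measurable event.
Only a candidate of depth $r$ can have $(G',f')$ as a regular child. If
$|G|=d+j$, its fresh order produces $(G',f')$ with probability
$1/((j+1)\binom ji)$.

Let $Z_j$ be the number of candidates with $|G|=d+j$. Since
$\mathcal F'\subset\mathcal F_{G\cup f}$, the tower property and the induction
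hypothesis give
\begin{equation}\label{eq:induct}
\E\big[\mathsf N_{r+1}(G',f')\,\big|\,\mathcal F'\big]\leq
\sum_{j=i}^{n-1}\frac{M_r\,2^{j-n}}{(j+1)^2\binom{n-1}j\binom ji}\,
\E[Z_j\,|\,\mathcal F'] .
\end{equation}

A candidate is specified by $f$ and by the discarded set
$D\equiv(G\cup f)\setminus(G'\cup f')$. By (R2), $f$ belongs to an
$\mathcal F'$-measurable set of size at most $R_r$. There are
$\binom{n-1-i}{j-i}$ choices of $D$. Fix $f$ and $D$, and note that
$D\subset(G\setminus\opt(G))\cup\ell$.

\smallskip\noindent\textbf{Case 1}. Suppose $\ell\notin D$. Then
$\opt(G)=\opt(G\setminus D)$ is $\mathcal F'$-measurable, and all columns of $D$
are non-improving at this basis. The conditional probability of this is at most
$2^{-(j-i)}$.

\smallskip\noindent\textbf{Case 2}. Suppose $\ell\in D$. There are $j-i$ choices
of $\ell$. Given $\mathcal F'$, the variable $s^{B'}_\ell$ is
$\mathcal N(0,1)$, so (R3) has probability at most $R_r/(i+1)$. Given also
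$p_\ell$, the basis $\opt(G)=\opt((G\setminus D)\cup\ell)$ is determined. The
other columns of $D$ are non-improving at it with probability $2^{-(j-i-1)}$.

\smallskip
Adding the two cases,
\begin{align*}
\E[Z_j\,|\,\mathcal F']
&\leq R_r\binom{n-1-i}{j-i}2^{i-j}\Big(1+\frac{2R_r(j-i)}{i+1}\Big)\\
&\leq3R_r^2\,\frac{j+1}{i+1}\binom{n-1-i}{j-i}2^{i-j}.
\end{align*}
Insert this in \eqref{eq:induct}. The identity
$\binom{n-1}j\binom ji=\binom{n-1}i\binom{n-1-i}{j-i}$ and the bound
$\sum_j1/(j+1)\leq1+\log N$ give the claim for $r+1$.
\end{proof}

\subsection{Completion of the proof}
Let $r_\ast$ be the least $r\geq0$ with $n^{(2/3)^{r+1}}\leq e$. It does not
depend on $t$. We have $r_\ast\leq C\log t$ and $\kappa_{r_\ast}\leq Ct$. By
\eqref{eq:kappa},
\[
M_r\leq n^6e^{C\log^2t}\qquad\text{for }r\leq r_\ast .
\]

\noindent(\textbf{Step 1}). We show that all nodes of depth at most $r_\ast$
behave well. Call a regular node $(G,f)$ of depth $r$ \emph{bad} in either of
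two situations:
\begin{itemize}
\item $r=0$ and $h|s_f|>\kappa_0^{3/2}$;
\item $h|s_f|\leq\kappa_r^{3/2}$, and a conclusion of Proposition
\ref{prop:node} fails with $\kappa=\kappa_r$.
\end{itemize}
These conditions depend only on $\mathcal F_{G\cup f}$ and on the fresh order at
the node. By \eqref{eq:kappa} and Proposition \ref{prop:node}, they have
$\Prob_\ast$-probability at most $CN^2e^{-t}$.

For each $j$ there are $\binom Ndn\binom{n-1}j$ triples $(B,J,f)$, and each has
$\Prob(\mathcal O)=2^{-d-j}$. By Proposition \ref{prop:transfer} and
\eqref{eq:PE}, the expected number of bad nodes of depth $r$ is at most
\[
CN^2e^{-t}M_r\binom Nd2^{-N}\sum_{j=0}^{n-1}\frac n{j+1}
\leq CN^5M_re^{-t}\,\Prob(\mathcal E).
\]
For $C_2$ large, it follows that
\begin{equation}\label{eq:nobad}
\Prob\big(\text{some node of depth at most $r_\ast$ is bad}\,\big|\,
\mathcal E\big)\leq e^{-t/2}.
\end{equation}

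\smallskip\noindent(\textbf{Step 2}). Suppose that no node of depth at most
$r_\ast$ is bad. We argue by induction on the depth, using Proposition
\ref{prop:node}-(3) and \eqref{eq:kappa}. Every node of depth $r\leq r_\ast$ is
then regular and satisfies $h|s_f|\leq\kappa_r^{3/2}$.

There are at most $n$ roots. By Proposition \ref{prop:node}-(2), the number of
nodes of depth at most $r_\ast$ is bounded by
\[
(r_\ast+1)\,n\prod_{r<r_\ast}C_0\kappa_rt^{3/2}\leq n^3e^{C\log^2t}.
\]
By Proposition \ref{prop:node}-(1), each node of depth $r_\ast$ has
$\mathsf V(G\cup f,\widetilde B)\leq e^{Ct^{9/10}}$.

\smallskip\noindent(\textbf{Step 3}). Define
\[
\overline T\equiv|\{\text{nodes of depth less than }r_\ast\}|
+\sum_{(G,f)\text{ of depth }r_\ast}\mathsf V(G\cup f,\widetilde B).
\]
On $\mathcal E$, this is the conditional expectation of $T$ given the data and
the forest down to depth $r_\ast$. It does not depend on $t$. By
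\eqref{eq:nobad} and Step 2,
\[
\Prob\big(\overline T>n^3e^{Ct^{9/10}}\,\big|\,\mathcal E\big)\leq e^{-t/2}
\qquad\text{for all }t\geq t_0 .
\]
Summing over $t=t_0,t_0+1,\ldots$ gives
\begin{align*}
\E(T\,|\,\mathcal E)=\E(\overline T\,|\,\mathcal E)
&\leq n^3\Big(e^{Ct_0^{9/10}}
+\sum_{i\geq0}e^{C(t_0+i+1)^{9/10}-(t_0+i)/2}\Big)\\
&\leq n^3\exp\big(C(\log N)^{9/10}\big).
\end{align*}
This proves Theorem \ref{thm:main}. \qed

\section{Proofs for Section \ref{sec:app}}\label{sec:proofapp}

\subsection{Proof of Corollary \ref{cor:ineq}}
Put $d\equiv N-n$, and let $\gamma^0$ be the independent starting objective.
Take a standard Gaussian matrix with $n+1$ columns and with rows indexed by
$[N]\cup\{\mathsf g,\mathsf o,\mathsf o'\}$. Rotate $\R^{n+1}$ so that row
$\mathsf g$ is a positive multiple of the last coordinate vector. The other rows
can then be written as $(w_i,\beta_i)$, $(\gamma,\cdot)$ and $(\gamma^0,\cdot)$.

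Let $\Lambda$ be the column space of this matrix. Up to positive scalings and
shifts of the objectives, the two programs minimize $x_{\mathsf o}$ and
$x_{\mathsf o'}$ over
\[
\{x\in\Lambda:\ x_{\mathsf g}=1,\ x_{[N]}\geq0\}.
\]
The subspace $\Lambda$ is uniformly distributed. It therefore has the law of the
kernel of a standard Gaussian $(d+2)\times(N+3)$ matrix, with columns $q_i$.

Condition on $q_{\mathsf o}$ and $q_{\mathsf o'}$. Projecting the kernel
equations onto the orthogonal complement of these two vectors gives $Ax=b$, with
$(A,b)$ standard Gaussian. The two remaining equations express $x_{\mathsf o}$
and $x_{\mathsf o'}$ as affine functions of $x_{[N]}$. After positive rescaling,
their coefficients $(c_i,c_i^0)$ are i.i.d.\ standard bivariate normal with some
correlation $\varrho$, and independent of $(A,b)$. Theorem \ref{thm:main} holds
uniformly in $\varrho$, and $\Prob(\mathcal E)$ does not depend on $\varrho$.
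This proves the first case. For the second case, omit $\mathsf o'$ and take
$\varrho=-1$. \qed

\subsection{Proof of Corollary \ref{cor:warm}}
Condition further on $B=\opt([N-1])$. This gives $\Prob_\ast$ with $f=N$ and
$h=n$. Except with probability $2e^{-t}$, we have $|s_f|\leq\sqrt{2t}$. If $f$
is not improving, the optimal basis does not change. If $f$ is improving and
$[N]$ is solvable, then $\opt([N])\in\mathcal L$. Apply Proposition
\ref{prop:level}-(1) with $\kappa=(n\sqrt{2t})^{2/3}\vee t$. \qed

\end{document}
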